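\documentclass[11pt,reqno]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,a4wide}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\XX}{\mathsf{X}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\mass}{\mathsf{m}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DIFF}{\mathrm{D}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\heat}{\mathrm{h}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\capa}{\mathrm{Cap}}
\newcommand{\Test}{\mathrm{Test}}
\newcommand{\TestV}{\mathrm{TestV}}
\newcommand{\LIPbs}{\mathrm{LIP}_{\mathrm{bs}}}
\newcommand{\eps}{\varepsilon}
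\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Hess}{Hess}

\title[A heat flow proof of the Rank-One Theorem]{A heat flow proof of the Rank-One Theorem on $\RCD$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the Rank-One Theorem of Antonelli, Brena and Pasqualetto for $\RCD(K,N)$ spaces. It rests on a monotonicity formula along the heat flow, and it also covers $\RCD(K,\infty)$ spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Rank-One Theorem in Euclidean spaces and beyond}
The derivative of a map $u\in\BV(\RR^n;\RR^k)$ is a matrix-valued measure $\DIFF u$. Its absolutely continuous part can have any rank, but its singular part cannot: the density $\DIFF u/|\DIFF u|$ is a matrix of rank one at $|\DIFF u|^s$-almost every point. This was conjectured by De Giorgi and Ambrosio \cite{DGA} and proved by Alberti \cite{Alb}.
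\smallskip

Several other proofs are now known. De Philippis and Rindler \cite{DPR} deduced the result from their structure theorem for measures under a linear differential constraint. Arroyo-Rabasa and Aussedat \cite{ARA} recently reproved that theorem, for operators of constant rank, by constructing suitable quasiconvex integrands. Both arguments use weak-$L^1$ bounds for singular integrals. Massaccesi and Vittone \cite{MV} found a short geometric proof, based on the rectifiability of the reduced boundaries of subgraphs and on a transversality lemma. Outside the Euclidean setting, the theorem has been proved in all Carnot groups by De Philippis, Gervani, Massaccesi and Vittone \cite{DPGMV}, and in $\RCD(K,N)$ spaces with $N<\infty$ by Antonelli, Brena and Pasqualetto \cite{ABP}.
\smallskip

The proof in \cite{ABP}, which is the only one we know of for $\RCD$ spaces, follows the plan of \cite{MV}. It needs much of the fine structure theory of these spaces: rectifiability of reduced boundaries, constancy of the dimension in codimension one, H\"older continuity of volumes of balls along geodesics, and bi-Lipschitz charts built from splitting maps. The proof given here needs none of this. It involves no blow-up, and it does not distinguish between the jump part and the Cantor part.

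\subsection{Main result}
On an $\RCD$ space the density $\DIFF F/|\DIFF F|$ is defined through an integration by parts formula. The formula is due to Brena and Gigli \cite{BG}, after the work of Bru\`e, Pasqualetto and Semola \cite{BPS} on sets of finite perimeter. The notation is recalled in Section~\ref{sec:prelim}.

\begin{thm}[{\cite[Theorem 3.13]{BG}}]\label{thm:GG}
Let $(\XX,\dist,\mass)$ be an $\RCD(K,\infty)$ space and $F\in\BV(\XX)^k$. There is $\nu_F=(\nu_1,\dots,\nu_k)\in L^0_\capa(T\XX)^k$, unique up to $|\DIFF F|$-null sets, such that $\sum_j|\nu_j|^2=1$ holds $|\DIFF F|$-almost everywhere and
\[
\sum_{j=1}^k\int F_j\operatorname{div}(v_j)\de\mass=-\sum_{j=1}^k\int v_j\cdot\nu_j\de|\DIFF F|\qquad\text{for all }v_1,\dots,v_k\in\TestV(\XX).
\]
\end{thm}

The right-hand side makes sense because $|\DIFF F|\ll\capa$, see \cite[Theorem 2.5]{BG}.

\begin{defn}[{\cite[Definition 1.2]{ABP}}]\label{def:rank}
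Given $\nu\in L^0_\capa(T\XX)^k$ and a Radon measure $\mu\ll\capa$, we write $\mathrm{Rk}(\nu)=1$ $\mu$-almost everywhere when one can find $\omega\in L^0_\capa(T\XX)$ and $\lambda_1,\dots,\lambda_k\in L^0(\capa)$ with $\nu_j=\lambda_j\omega$ $\mu$-almost everywhere, for $j=1,\dots,k$.
\end{defn}

\begin{thm}[Rank-One Theorem]\label{thm:main}
Let $(\XX,\dist,\mass)$ be an $\RCD(K,N)$ space, with $K\in\RR$ and $N\in[1,\infty]$. For every $k\geq1$ and every $F\in\BV(\XX)^k$ we have
\[
\mathrm{Rk}(\nu_F)=1\qquad|\DIFF F|^s\text{-almost everywhere},
\]
where $|\DIFF F|^s$ is the part of $|\DIFF F|$ that is singular with respect to $\mass$.
\end{thm}

For $N<\infty$ this is \cite[Theorem 1.3]{ABP}. It is noted in \cite{ABP} that the method used there does not readily extend to $N=\infty$, and to our knowledge that case is new. Since every $\RCD(K,N)$ space is an $\RCD(K,\infty)$ space, we work with $N=\infty$ throughout.

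\subsection{Outline of the proof}
It is enough to treat two bounded functions $f_1,f_2\in\BV(\XX)$. Set $f_3=f_1+f_2$. Two vectors $v_1,v_2$ are parallel exactly when the triangle with sides $|v_1|,|v_2|,|v_1+v_2|$ is degenerate. So we have to show that the densities of $|\DIFF f_1|^s,|\DIFF f_2|^s,|\DIFF f_3|^s$ are the sides of a degenerate triangle, which is a statement about scalar measures.
\smallskip

Let us describe the argument in $\RR^n$. Let $U_t$ be the heat flow of $(f_1,f_2,f_3)$ and let $W=(1+|\nabla U_t|^2)^{1/2}$. The quantity $\mathcal A(t)=\int(W-1)$ satisfies
\begin{equation}\label{eq:diss}
-\mathcal A'(t)=\int\frac{|\nabla^2U_t|^2-|\nabla W|^2}{W}\geq0 .
\end{equation}
It is also bounded, because the $f_j$ have bounded variation. Hence it varies very little on a short time interval $(0,t)$.

The symmetry of the Hessian implies that the integrand in \eqref{eq:diss} is at least $\theta\,|\nabla^2U_t|^2/(2W)$, where $\theta=|\nabla U_t^1\wedge\nabla U_t^2|^2/W^4$ measures how far $\nabla U_t$ is from having rank one (Lemma~\ref{lem:kato}). Away from rank-one matrices, therefore, \eqref{eq:diss} controls the \emph{whole} Hessian. This leaves room to subtract from $W$ a small multiple of
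\[
\Psi_M=\theta^3\,W\,\eta(W/M),
\]
where the cut-off $\eta$ selects the region $W\geq M$, without losing monotonicity (Proposition~\ref{prop:mono}). By scaling, the small multiple does not depend on $M$. Now $\int\Psi_M$ vanishes at a given time $t>0$ if $M$ is large, and going back in time it can grow at most by a constant times the growth of $\mathcal A$. So it is small on all of $(0,t)$. In other words, as $t\searrow0$ the gradients $\nabla U_t$ can concentrate only near rank-one matrices, and the theorem follows.
\smallskip

On an $\RCD$ space the Bochner identity behind \eqref{eq:diss} becomes an inequality. It has the right sign for us, because our integrands are nondecreasing functions of the three numbers $|\nabla U_t^j|^2$. This is the reason for encoding the angle between two gradients by a triangle.
\smallskip

Several ideas in this argument come from elsewhere. Lemma~\ref{lem:kato} is an elementary inequality of refined Kato type; see \cite{CGH} for the general principle. Designing an integrand that is monotone along the heat flow is the Bellman function method \cite{Vol}, and Bruno and Pasqualotto \cite{BP} use such monotonicity to prove quasiconvexity. The growth of the $L^1$ norm across scales serves as a finite budget in the work of Ayoush, Stolyarov and Wojciechowski \cite{ASW} on martingales and of Stolyarov \cite{Sto} on heat extensions. On $\RCD$ spaces, the equality case of the related $1$-Bakry--\'Emery estimate was exploited by Ambrosio, Bru\`e and Semola \cite{ABS}.

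The closest Euclidean works that we know are the following. In \cite{ARA} a convex integrand is given a concave perturbation away from the wave cone, as ours is; there the perturbation is justified by singular integral estimates. Gennaioli and Rindler \cite{GR} use the heat flow to study concentrations under first-order differential constraints, and obtain equi-integrability in convex cones that avoid the wave cone. De Philippis, Gennaioli, Pigati and Rindler \cite{DPGPR} study measures under such constraints through entropy and Fisher information along the heat flow. No result from the works named in the last two paragraphs is used below, and neither is any result from \cite{ABP}.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} states the standard facts that we quote, and derives from them two routine lemmas on $\BV$ functions. Section~\ref{sec:mono} contains the monotonicity formula, and Section~\ref{sec:final} the proof of Theorem~\ref{thm:main}.

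\section{Preliminaries}\label{sec:prelim}
The letter $C$ denotes an absolute constant, not always the same one. Integrals are over $\XX$ unless a domain is indicated, and $|\cdot|$ is the Euclidean norm on $\RR^k$.

\subsection{Metric measure spaces}
The space $(\XX,\dist)$ is complete and separable. The Borel measure $\mass$ is finite on bounded sets and, as in \cite{BG}, has full support. We write $\lip f$ for the local Lipschitz constant of $f$, and $\LIPbs(\XX)$ for the Lipschitz functions with bounded support. For $F\in L^1(\mass)^k$ and $\Omega\subseteq\XX$ open, set
\begin{equation}\label{eq:TV}
|\DIFF F|(\Omega)\coloneqq\inf\ \varliminf_{n\to\infty}\int_\Omega\Big(\sum_{j=1}^k(\lip F^n_j)^2\Big)^{1/2}\de\mass,
\end{equation}
the infimum being over all sequences of locally Lipschitz maps $F^n\to F$ in $L^1_{\rm loc}(\Omega)^k$. The space $\BV(\XX)$ consists of the $f\in L^1(\mass)$ with $|\DIFF f|(\XX)<\infty$. For $F\in\BV(\XX)^k$, the set function \eqref{eq:TV} extends to a finite Borel measure. We use the following properties of $f,g\in\BV(\XX)$; see \cite{Mir,ADM} and the preliminaries of \cite{BG}.
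\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} Subadditivity: $|\DIFF(f+g)|\leq|\DIFF f|+|\DIFF g|$.
\item\label{B2} Coarea formula: $|\DIFF f|=\int_\RR|\DIFF\chi_{\{f>r\}}|\de r$.
\item\label{B3} Approximation: there are $f^n\in\LIPbs(\XX)$ such that $f^n\to f$ in $L^1(\mass)$ and $(\lip f^n)\,\mass\rightharpoonup|\DIFF f|$ in duality with $C_b(\XX)$.
\end{enumerate}

\subsection{\texorpdfstring{$\RCD$}{RCD} spaces}
From now on $(\XX,\dist,\mass)$ is an $\RCD(K,\infty)$ space. We use the calculus of \cite{Gig}. In particular, vector fields form a Hilbert module, so pointwise computations with vector fields and tensors are the same as in a Hilbert space. Tensors carry the Hilbert--Schmidt norm.

\subsubsection{Sobolev calculus on $\RCD$ spaces}
Let
\[
\Test(\XX)\coloneqq\big\{g\in D(\Delta)\cap L^\infty(\mass):\ |\nabla g|\in L^\infty(\mass),\ \Delta g\in W^{1,2}(\XX)\big\},
\]
and let $\Test^\infty(\XX)$ be the subspace where also $\Delta g\in L^\infty(\mass)$. The space $\TestV(\XX)$ is spanned by the vector fields $\varphi\nabla g$ with $\varphi,g\in\Test^\infty(\XX)$. Our main tool is the Bochner inequality.

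\begin{thm}[{\cite{Sav}, \cite[Theorem 3.3.8 and Proposition 3.3.22]{Gig}}]\label{thm:bochner}
Every $g\in\Test(\XX)$ has a Hessian, which is a symmetric tensor with $|\Hess g|\in L^2(\mass)$. Moreover $|\nabla g|^2\in W^{1,2}(\XX)$,
\begin{equation}\label{eq:gradsq}
\nabla|\nabla g|^2=2\Hess g(\nabla g,\cdot),
\end{equation}
and for every nonnegative $\varphi\in\LIPbs(\XX)$,
\begin{equation}\label{eq:bochner}
2\int\varphi\,\nabla g\cdot\nabla\Delta g\de\mass\leq-\int\Big(\nabla\varphi\cdot\nabla|\nabla g|^2+2\varphi|\Hess g|^2+2K\varphi|\nabla g|^2\Big)\de\mass .
\end{equation}
\end{thm}

\begin{rem}\label{rem:bochner}
Inequality \eqref{eq:bochner} holds for every bounded nonnegative $\varphi$ that is the sum of a constant and of a function in $W^{1,2}(\XX)$. If the constant is zero, this follows from the density of $\LIPbs(\XX)$ in $W^{1,2}(\XX)$ and truncation. In general, apply this case to $\varphi\,(1-\dist(\cdot,B_R(\bar x)))^+$ and let $R\to\infty$. Dominated convergence applies because $\big|\nabla|\nabla g|^2\big|\in L^1(\mass)\cap L^2(\mass)$, by \eqref{eq:gradsq}.
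\end{rem}

We denote by $\capa$ the Sobolev $2$-capacity and by $L^0_\capa(T\XX)$ the capacitary tangent module of \cite[Theorem 3.6]{DGP}. This is a Hilbert module over $L^0(\capa)$. It is generated by the gradients of the functions $g\in\Test^\infty(\XX)$, whose norms are bounded $\capa$-almost everywhere. Hence, for $w\in L^0_\capa(T\XX)$ and a finite measure $\mu\ll\capa$,
\begin{equation}\label{eq:generate}
w\cdot\nabla g=0\ \ \mu\text{-a.e.\ for every }g\in\Test^\infty(\XX)\quad\Longrightarrow\quad w=0\ \ \mu\text{-a.e.}
\end{equation}

\subsubsection{Heat flow}
The heat flow $\heat_t=e^{t\Delta}$ is a symmetric Markov semigroup, strongly continuous in $L^1(\mass)$ and $L^2(\mass)$. It has the following properties \cite{AGS14,AGMR,AGS15,Sav}.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} For $t>0$, $\heat_t$ is given by a probability kernel. Thus it acts on bounded Borel functions, and on finite measures by $\int\varphi\de\heat_t\mu=\int\heat_t\varphi\de\mu$. If $\varphi\in C_b(\XX)$, then $\heat_t\varphi\in C_b(\XX)$, and $\heat_t\varphi\to\varphi$ pointwise as $t\searrow0$.
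\item\label{H2} If $f\in L^2(\mass)\cap L^\infty(\mass)$ and $t>0$, then $\heat_tf\in\Test(\XX)$. It is Lipschitz, with a constant that is locally bounded in $t$, and $\lip\heat_tf=|\nabla\heat_tf|$ $\mass$-almost everywhere (for the last identity see \cite[Theorem 3.17]{AGS15}). By the spectral theorem, $t\mapsto\heat_tf$ is of class $C^1$ from $(0,\infty)$ to $W^{1,2}(\XX)$, with derivative $\Delta\heat_tf$.
\item\label{H3} If $f\in W^{1,2}(\XX)$, then $|\nabla\heat_tf|\leq e^{-Kt}\heat_t|\nabla f|$ $\mass$-almost everywhere.
\end{enumerate}

\subsubsection{$\BV$ calculus on $\RCD$ spaces}
The next two lemmas are standard, compare \cite{BPS,BG}. We prove them in the form that we need. The first expresses the linearity of the derivative.

\begin{lem}\label{lem:linear}
Let $F\in\BV(\XX)^k$, $\nu_F=(\nu_1,\dots,\nu_k)$ and $a\in\RR^k$. Then $|\DIFF(a\cdot F)|=\big|\sum_ja_j\nu_j\big|\,|\DIFF F|$.
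\end{lem}

\begin{proof}
Let $f=a\cdot F$. By \eqref{eq:TV} we have $|\DIFF f|=\rho\,|\DIFF F|$ for a Borel function $0\leq\rho\leq|a|$. Set $w=\sum_ja_j\nu_j-\rho\,\nu_f$, and take $\varphi,g\in\Test^\infty(\XX)$. Apply Theorem~\ref{thm:GG} to $F$ with $v_j=a_j\varphi\nabla g$, and to $f$ with $v=\varphi\nabla g$. The left-hand sides agree, so
\[
\int\varphi\,w\cdot\nabla g\de|\DIFF F|=0 .
\]
The same then holds for all $\varphi\in\LIPbs(\XX)$, since such a $\varphi$ is the bounded pointwise limit, as $s\searrow0$, of the functions $s^{-1}\int_s^{2s}\heat_t\varphi\de t\in\Test^\infty(\XX)$. Therefore $w\cdot\nabla g=0$ $|\DIFF F|$-almost everywhere. By \eqref{eq:generate} we get $w=0$, and so $|\sum_ja_j\nu_j|=\rho$, $|\DIFF F|$-almost everywhere.
\end{proof}

\begin{lem}\label{lem:approx}
Let $f_1,f_2,f_3\in\BV(\XX)\cap L^\infty(\mass)$, and let $\mu$ be a finite Borel measure with $|\DIFF f_j|=\sigma_j\mu$. Set $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ and $z_t=(|\nabla\heat_tf_1|,|\nabla\heat_tf_2|,|\nabla\heat_tf_3|)$. Then
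\begin{equation}\label{eq:mass}
\sup_{0<t\leq1}\int|z_t|\de\mass<\infty,
\end{equation}
and for every nonnegative $\varphi\in C_b(\XX)$ and $j=1,2,3$,
\begin{equation}\label{eq:limits}
\varliminf_{t\searrow0}\int\varphi\,z_{t,j}\de\mass\geq\int\varphi\,\sigma_j\de\mu,
\qquad
\varlimsup_{t\searrow0}\int\varphi\,|z_t|\de\mass\leq\int\varphi\,|\sigma|\de\mu .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:TV} and \ref{H2} we have $|\DIFF f_j|(\Omega)\leq\varliminf_{t\searrow0}\int_\Omega z_{t,j}\de\mass$ for every open set $\Omega$. Take $\Omega=\{\varphi>r\}$ and integrate in $r>0$. Fatou's lemma gives the first inequality in \eqref{eq:limits}.

Next, let $f^n\to f_j$ be as in \ref{B3}, and let $g^n$ be the truncation of $f^n$ at the levels $\pm\|f_j\|_{L^\infty}$. Then $|\nabla g^n|\leq\lip f^n$ and $g^n\to f_j$ in $L^2(\mass)$, so that $\heat_tg^n\to\heat_tf_j$ in $W^{1,2}(\XX)$. By Fatou's lemma, \ref{H3} and \ref{H1},
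\[
\int\varphi\,z_{t,j}\de\mass\leq e^{-Kt}\lim_{n\to\infty}\int\heat_t\varphi\,\lip f^n\de\mass=e^{-Kt}\int\heat_t\varphi\de|\DIFF f_j| .
\]
That is, $z_{t,j}\mass\leq e^{-Kt}\heat_t(\sigma_j\mu)$. Hence $(a\cdot z_t)\mass\leq e^{-Kt}\heat_t(|\sigma|\mu)$ for every unit vector $a\in[0,\infty)^3$. Taking the supremum over a countable dense set of such vectors, we obtain $|z_t|\mass\leq e^{-Kt}\heat_t(|\sigma|\mu)$. By \ref{H1}, this gives \eqref{eq:mass} and the second inequality in \eqref{eq:limits}.
\end{proof}

\section{Main results}

\subsection{Monotonicity formula along the heat flow}\label{sec:mono}
For $q\in Q\coloneqq[0,\infty)^3$ define
\[
W(q)\coloneqq\sqrt{1+q_1+q_2+q_3},\qquad
G(q)\coloneqq q_1q_2-\tfrac14(q_3-q_1-q_2)^2,\qquad
\theta(q)\coloneqq\frac{G(q)}{W(q)^4}.
\]
These functions are smooth, and $|\theta|\leq1$ on $Q$. For two vectors $v_1,v_2$ of a Hilbert space,
\begin{equation}\label{eq:gram}
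G\big(|v_1|^2,|v_2|^2,|v_1+v_2|^2\big)=|v_1|^2|v_2|^2-(v_1\cdot v_2)^2=|v_1\wedge v_2|^2\geq0 .
\end{equation}

\begin{lem}[Refined Kato inequality]\label{lem:kato}
Let $g_1,g_2\in\Test(\XX)$ and $g_3=g_1+g_2$. Set $q=(|\nabla g_j|^2)_{j=1}^3$ and $|H|^2=\sum_{j=1}^3|\Hess g_j|^2$. Then, $\mass$-almost everywhere,
\[
|H|^2-\big|\nabla (W(q))\big|^2\geq\tfrac12\,\theta(q)\,|H|^2 .
\]
\end{lem}

\begin{proof}
Write $W,\theta$ for $W(q),\theta(q)$, and $v_j=\nabla g_j$. The claim is trivial where $\nabla W=0$. Elsewhere let $e=\nabla W/|\nabla W|$, and write $v_j=a_je+w_j$ with $w_j\cdot e=0$. The symmetric part $S_j$ of $v_j\otimes e$ satisfies
\[
|S_j|^2=a_j^2+\tfrac12|w_j|^2=|v_j|^2-\tfrac12|w_j|^2 .
\]
By \eqref{eq:gradsq} and the symmetry of the Hessian, $W|\nabla W|=\sum_j\Hess g_j(v_j,e)=\sum_j\langle\Hess g_j,S_j\rangle$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
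W^2|\nabla W|^2\leq|H|^2\sum_j|S_j|^2\leq|H|^2\Big(W^2-\tfrac12\big(|w_1|^2+|w_2|^2\big)\Big).
\end{equation}
On the other hand $v_1\wedge v_2=w_1\wedge v_2+a_1\,e\wedge w_2$, and hence, by \eqref{eq:gram},
\[
\theta W^4=|v_1\wedge v_2|^2\leq\big(|w_1||v_2|+|v_1||w_2|\big)^2\leq W^2\big(|w_1|^2+|w_2|^2\big).
\]
Insert this in \eqref{eq:CS} and divide by $W^2$.
\end{proof}

Fix once and for all a smooth function $\eta\colon\RR\to[0,1]$ with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$. For $M\geq1$ define on $Q$
\[
\Psi_M\coloneqq\theta^3\,W\,\eta(W/M).
\]
We denote derivatives with respect to $q$ by $\partial$. We have $\partial_jW=1/(2W)$, the function $G$ is a quadratic form, and $W\leq 2M$ wherever a derivative of $\eta(W/M)$ is nonzero. Therefore
\[
|\partial^\alpha\theta|\leq CW^{-2|\alpha|},\qquad\big|\partial^\alpha\big(W\eta(W/M)\big)\big|\leq CW^{1-2|\alpha|}\qquad\text{for }|\alpha|\leq2 .
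\]
When $\theta^3$ is differentiated at most twice, a factor $\theta$ survives. The Leibniz rule thus gives
\begin{equation}\label{eq:symbol}
|\partial_j\Psi_M|\leq C\,\frac{|\theta|}{W},\qquad|\partial_i\partial_j\Psi_M|\leq C\,\frac{|\theta|}{W^3}\qquad\text{on }Q,
\end{equation}
with $C$ independent of $M$.
\smallskip

For the rest of this subsection fix $f_1,f_2\in\BV(\XX)\cap L^\infty(\mass)$ and $f_3=f_1+f_2$. For $z\in\RR^3$ write $z^2=(z_1^2,z_2^2,z_3^2)$. With $z_t$ as in Lemma~\ref{lem:approx}, set
\[
q_t\coloneqq z_t^2,\qquad
\mathcal A(t)\coloneqq\int\big(W(q_t)-1\big)\de\mass,\qquad
\mathcal P_M(t)\coloneqq\int\Psi_M(q_t)\de\mass .
\]
By \eqref{eq:gram} we have $\theta(q_t)\geq0$, and so $\Psi_M(q_t)\geq0$. By \eqref{eq:mass}, the number $L\coloneqq\sup_{0<t\leq1}\int|z_t|\de\mass$ is finite.

\begin{prop}[Monotonicity formula]\label{prop:mono}
There is an absolute constant $\eps_0>0$ such that, for all $\eps\in[0,\eps_0]$ and $M\geq1$, the function
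\[
t\longmapsto\mathcal A(t)-\eps\,\mathcal P_M(t)-2|K|L\,t
\]
is finite and nonincreasing on $(0,1]$.
\end{prop}

\begin{proof}
Let $B=W-1-\eps\Psi_M$, so that $B(0)=0$. If $\eps_0$ is small, then \eqref{eq:symbol} gives
\begin{equation}\label{eq:increasing}
0\leq\partial_jB\leq1/W\qquad\text{on }Q .
\end{equation}
By \ref{H2}, the curve $t\mapsto q_t$ is of class $C^1$ from $(0,\infty)$ to $L^1(\mass)^3$. Since $B$ is smooth, has bounded gradient and vanishes at $0$, the function $t\mapsto\int B(q_t)\de\mass$ is finite and differentiable, and
\[
\frac{\mathrm d}{\mathrm dt}\int B(q_t)\de\mass=\sum_{j=1}^32\int\partial_jB(q)\,\nabla g_j\cdot\nabla\Delta g_j\de\mass ,
\]
where $g_j=\heat_tf_j$ and $q=q_t$. The components of $q$ belong to $W^{1,2}(\XX)\cap L^\infty(\mass)$. So, by \eqref{eq:increasing} and Remark~\ref{rem:bochner}, we can apply \eqref{eq:bochner} to $g_j$ with $\varphi=\partial_jB(q)$. Summing over $j$ and using the chain rule, we get
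\begin{equation}\label{eq:derivative}
\frac{\mathrm d}{\mathrm dt}\int B(q_t)\de\mass\leq-\int\mathcal D[B]\de\mass-2K\int\sum_j\partial_jB(q)\,q_j\de\mass ,
\end{equation}
where for a smooth function $\Phi$ on $Q$ we set
\[
\mathcal D[\Phi]\coloneqq\sum_{i,j}\partial_i\partial_j\Phi(q)\,\nabla q_i\cdot\nabla q_j+2\sum_j\partial_j\Phi(q)\,|\Hess g_j|^2 .
\]

We claim that $\mathcal D[B]=\mathcal D[W]-\eps\mathcal D[\Psi_M]$ is nonnegative. We use the notation of Lemma~\ref{lem:kato} and of its proof. Since $\partial_jW=1/(2W)$ and $\partial_i\partial_jW=-1/(4W^3)$, that lemma gives
\[
\mathcal D[W]=\frac{|H|^2-|\nabla W|^2}{W}\geq\frac12\,\frac{\theta\,|H|^2}{W}.
\]
By \eqref{eq:gradsq} we have $|\nabla q_j|\leq2W|H|$, so \eqref{eq:symbol} gives
\[
\big|\mathcal D[\Psi_M]\big|\leq C\,\frac{\theta\,|H|^2}{W}.
\]
The claim follows as soon as $C\eps_0\leq1/2$.

Finally, \eqref{eq:increasing} gives $0\leq\sum_j\partial_jB(q)\,q_j\leq|z_t|^2/W\leq|z_t|$. Hence the right-hand side of \eqref{eq:derivative} is at most $2|K|L$ for $t\leq1$.
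\end{proof}

\begin{cor}\label{cor:noconc}
We have $\displaystyle\lim_{M\to\infty}\ \varlimsup_{s\searrow0}\ \mathcal P_M(s)=0$.
\end{cor}

\begin{proof}
Let $b(t)=\mathcal A(t)-2|K|Lt$. By Proposition~\ref{prop:mono} with $\eps=0$, the function $b$ is nonincreasing on $(0,1]$. It is at most $L$, because $W(q_t)-1\leq|z_t|$. So it has a finite limit $b(0^+)$.

Fix $t\in(0,1]$. By \ref{H2} the function $W(q_t)$ is bounded, and hence $\mathcal P_M(t)=0$ for all large $M$. For such $M$ and all $s\in(0,t)$, Proposition~\ref{prop:mono} with $\eps=\eps_0$ gives
\[
\eps_0\,\mathcal P_M(s)\leq b(s)-b(t)\leq b(0^+)-b(t).
\]
Let $s\searrow0$, then $M\to\infty$, and finally $t\searrow0$.
\end{proof}

\subsection{Rank-One Theorem}\label{sec:final}
We first prove a version of the theorem that involves only total variations. Let
\[
T\coloneqq\big\{z\in[0,\infty)^3:\ G(z^2)>0\big\}.
\]
This is an open cone. By Heron's formula, it consists of the triples of side lengths of nondegenerate triangles.

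\begin{prop}\label{prop:triangle}
Let $f_1,f_2\in\BV(\XX)$ and $f_3=f_1+f_2$. Let $\mu$ be a finite Borel measure with $|\DIFF f_j|=\sigma_j\mu$, and let $\mu^s$ be its singular part with respect to $\mass$. Then $\sigma=(\sigma_1,\sigma_2,\sigma_3)\notin T$ at $\mu^s$-almost every point.
\end{prop}

\begin{proof}
\textbf{Step 1: Bounded functions.} Assume that $f_1,f_2\in L^\infty(\mass)$, and use the notation of Section~\ref{sec:mono}. Fix a unit vector $a\in T$. The function $z\mapsto G(z^2)$ is continuous and homogeneous of degree $4$. So there are $\kappa\in(0,1)$ and $\delta>0$ such that
\[
G(z^2)\geq4\delta|z|^4\qquad\text{whenever}\qquad\ell(z)\coloneqq a\cdot z-\kappa|z|>0 .
\]
As $a$ varies, the open cones $\{\ell>0\}$ cover $T$, and countably many of them suffice. It is therefore enough to prove that $\ell(\sigma)\leq0$ $\mu^s$-almost everywhere.

Let $M\geq1$. At a point where $\ell(z_t)>2M$ we have $|z_t|>2M$. There $\eta(W(q_t)/M)=1$ and $W(q_t)^2\leq2|z_t|^2$, so that $\theta(q_t)\geq\delta$ and $\Psi_M(q_t)\geq\delta^3|z_t|\geq\delta^3\ell(z_t)$. Since $\Psi_M(q_t)$ is nonnegative, we conclude that
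\begin{equation}\label{eq:pointwise}
\ell(z_t)\leq2M+\delta^{-3}\Psi_M(q_t)\qquad\mass\text{-almost everywhere.}
\end{equation}

Let $E\subseteq\XX$ be a nonempty compact set with $\mass(E)=0$, and let $\varphi_n=(1-n\,\dist(\cdot,E))^+$. The components of $a$ are nonnegative, so \eqref{eq:limits} and \eqref{eq:pointwise} give
\[
\int\varphi_n\,\ell(\sigma)\de\mu\leq\varliminf_{t\searrow0}\int\varphi_n\,\ell(z_t)\de\mass\leq2M\int\varphi_n\de\mass+\delta^{-3}\varlimsup_{t\searrow0}\mathcal P_M(t).
\]
Let $n\to\infty$. Then $\varphi_n\searrow\chi_E$, and $\int\varphi_n\de\mass\to\mass(E)=0$ because $\varphi_1$ has bounded support. Next let $M\to\infty$ and use Corollary~\ref{cor:noconc}. We obtain $\int_E\ell(\sigma)\de\mu\leq0$. By the inner regularity of $\mu$, the same holds for every Borel set $E$ with $\mass(E)=0$. Hence $\ell(\sigma)\leq0$ $\mu^s$-almost everywhere.
\medskip

\textbf{Step 2: Truncation.} In the general case, let $f_j^R=\max\{-R,\min\{f_j,R\}\}$ for $j=1,2$, and let $f_3^R=f_1^R+f_2^R$. By \ref{B2}, for $j=1,2$ we have $|\DIFF f_j^R|\leq|\DIFF f_j|$ and
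\[
|\DIFF(f_j-f_j^R)|(\XX)=\int_{\{|r|>R\}}|\DIFF\chi_{\{f_j>r\}}|(\XX)\de r\longrightarrow0\qquad\text{as }R\to\infty .
\]
By \ref{B1} it follows, for $j=1,2,3$, that $|\DIFF f_j^R|=\sigma_j^R\mu$ with $\sigma_j^R\to\sigma_j$ in $L^1(\mu)$. By Step~1, $\sigma^R\notin T$ $\mu^s$-almost everywhere. Since $T$ is open, this property passes to the limit along a sequence that converges $\mu$-almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\nu_F=(\nu_1,\dots,\nu_k)$ and fix $i,j\in\{1,\dots,k\}$. By Lemma~\ref{lem:linear}, the densities of $|\DIFF F_i|$, $|\DIFF F_j|$ and $|\DIFF(F_i+F_j)|$ with respect to $\mu=|\DIFF F|$ are $|\nu_i|$, $|\nu_j|$ and $|\nu_i+\nu_j|$. Proposition~\ref{prop:triangle} and \eqref{eq:gram} then give
\begin{equation}\label{eq:parallel}
|\nu_i|^2|\nu_j|^2=(\nu_i\cdot\nu_j)^2\qquad|\DIFF F|^s\text{-almost everywhere.}
\end{equation}
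Let $E_i$ be the Borel set where $i$ is the smallest index with $|\nu_i|>0$. These sets are disjoint, and they cover $|\DIFF F|$-almost all of $\XX$. Define
\[
\omega\coloneqq\sum_{i=1}^k\chi_{E_i}\frac{\nu_i}{|\nu_i|}\in L^0_\capa(T\XX),\qquad\lambda_j\coloneqq\nu_j\cdot\omega\in L^0(\capa).
\]
On $E_i$ we have $|\nu_j-\lambda_j\omega|^2=|\nu_j|^2-(\nu_i\cdot\nu_j)^2/|\nu_i|^2$, which vanishes $|\DIFF F|^s$-almost everywhere by \eqref{eq:parallel}. Thus $\nu_j=\lambda_j\omega$ $|\DIFF F|^s$-almost everywhere for every $j$, as required by Definition~\ref{def:rank}.
\end{proof}

\end{document}
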